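\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hreg}{\mathfrak{h}_{\mathrm{reg}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eu}{\mathbf{eu}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\title[Characters and the unitary dual]{Characters and the unitary dual for rational Cherednik algebras of all complex reflection groups}
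\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the characters, Lie algebra cohomology and signature characters of the irreducible modules in category $\OO$ for the rational Cherednik algebra of any complex reflection group. They are given by a finite recursion of Kazhdan--Lusztig type in the character ring of the group. We also classify the unitary modules. The key step is a Casselman--Osborne theorem for a Hodge grading. We deduce it from a second result: the center and cocenter of the generic Hecke algebra of any complex reflection group are free and commute with specialization.
\end{abstract}

\maketitle

\section{Introduction}

The character of an irreducible highest weight module over a semisimple Lie algebra is given by Kazhdan--Lusztig polynomials \cite{KL}. The coefficients of these polynomials are multiplicities in Lie algebra cohomology \cite{V}. For real groups, refinements of them compute the signatures of invariant forms and so decide unitarity \cite{ALTV}.

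The same questions arise for the rational Cherednik algebra $\bH=\bH_{1,c}$ of a complex reflection group $W\subset GL(\h)$ \cite{EG}. Its category $\OO$ has standard modules $M(\lambda)$ and irreducible modules $L(\lambda)$, indexed by $\lambda\in\Irr(W)$ \cite{GGOR}. The characters of the $L(\lambda)$ were found for symmetric groups in \cite{R} and for $G(r,1,n)$ in \cite{RSVV,L,W}, by methods tied to affine Lie theory of type $A$. Other groups have been treated individually, for instance the dihedral groups \cite{Ch} and $G_{12}$ \cite{BP}. Norton \cite{N} computed most blocks for the exceptional Coxeter groups with equal parameters, leaving several blocks of $E_8$ open. Unitary modules were classified for symmetric and dihedral groups in \cite{ES} and for $G(r,1,n)$ in \cite{G}. Signature characters were studied in \cite{Ve,SA}. Huang and Wong \cite{HW} proved a Casselman--Osborne theorem for $\bH$ and a Hodge decomposition for unitary modules, and they related Lie algebra cohomology to the Dirac cohomology of \cite{C}.

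\smallskip
This paper solves the character problem and the unitarity problem for every $W$ and every parameter. We compute the polynomials
$$P_{\sigma\lambda}(v)=\sum_p\dim\Hom_W\big(\sigma,H_p(\h^*,L(\lambda))\big)\,v^p .$$
We may assume that $c$ is \emph{real}, that is, $c(s^{-1})=\overline{c(s)}$ for all reflections $s$. Indeed, Proposition \ref{prop:complex} replaces any parameter by an explicit real one with the same polynomials.

Here is the recursion. Let $c_\sigma$ be the lowest eigenvalue of the Euler element on $M(\sigma)$, which is a linear function of $c$ (see \eqref{eq:euler}). Fix $\lambda$ and put $k_\sigma=c_\sigma-c_\lambda$. We work with polynomials in $u$ over the character ring of $W$, and set
$$\Omega_j=\sum_{i=0}^j(-u)^i\,[\wedge^i\h^*\otimes S^{j-i}\h^*].$$
If $Q\in\Z[u]$ has lowest degree $i$ and highest degree $j$, let $Q^-$ be the sum of its terms of degree less than $(i+j)/2$. Put $0^-=0$. Starting from $F_0=\lambda$, define for $k\geq1$
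\begin{equation}\label{eq:rec}
\sum_\sigma Q_{k,\sigma}\,\sigma=\sum_{j=1}^k\Omega_jF_{k-j},\qquad
F_k=-\sum_{\sigma:\,k_\sigma>k}Q_{k,\sigma}\,\sigma-\sum_{\sigma:\,k_\sigma=k}Q_{k,\sigma}^-\,\sigma .
\end{equation}
Then $F(q,u)=\sum_kF_kq^k$ is a polynomial. Write $\Lambda(q)=\sum_p(-q)^p[\wedge^p\h^*]$.

\smallskip
\noindent\textbf{Theorem A (Theorem \ref{thm:KL}).} \textit{The graded $W$-character of $L(\lambda)$ is $F(q,1)/\Lambda(q)$. For $\sigma\ne\lambda$, the polynomial $P_{\sigma\lambda}$ is zero unless $k_\sigma$ is a positive integer. In that case it is the unique polynomial without constant term such that, for some integer $l$,}
$$Q_{k_\sigma,\sigma}(v^2)=v^l\big(P_{\sigma\lambda}(-v)-P_{\sigma\lambda}(-v^{-1})\big).$$

Theorem A also gives the Dirac cohomology of $L(\lambda)$, and the decomposition matrices of all Hecke algebras of complex reflection groups over $\C$ (Corollary \ref{cor:hecke}). For $G(r,1,n)$ these matrices are given by Ariki's theorem \cite{A}. Another specialization of $F$ gives the signature.

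\smallskip
\noindent\textbf{Theorem B (Theorem \ref{thm:unitary}).} \textit{The signature character of $L(\lambda)$ is $F(q,-1)/\Lambda(q)$. The module $L(\lambda)$ is unitary if and only if no $W$-type $\sigma$ occurs in it in a degree less than $k_\sigma$. This is decided by $N$ steps of a recursion on characters of $W$, where $N$ is the number of reflections. The set of real $c$ for which $L(\lambda)$ is unitary is a union of faces of the finite arrangement $\{k_\sigma=k\}$, $\sigma\in\Irr(W)$, $1\le k\le N$.}

\smallskip
The variable $u$ records the second degree in a Hodge decomposition $L(\lambda)=\bigoplus L^{a,b}$. This decomposition passes to Lie algebra homology. The recursion works because the Hodge type of a homology class is determined by its degree and its $W$-type.

\smallskip
\noindent\textbf{Theorem C (Theorem \ref{thm:CO}).} \textit{There is a function $\ell$ on $\Irr(W)$, depending on $c$, with the following property. If $\sigma$ occurs in $H_p(\h^*,L(\lambda))$ with Hodge type $(a,b)$, then $2b+p=\ell(\sigma)-\ell(\lambda)$.}

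\smallskip
To prove Theorem C we show that a certain derivation of category $\OO$ is inner. This requires that the center of the Hecke algebra does not grow under specialization. That fact is due to Geck, Pfeiffer and Rouquier for Coxeter groups \cite{GP,GR}, and to Hu and Shi for $G(r,1,n)$ \cite{HS}. Chavli and Pfeiffer \cite{CP} found integral bases of the center for some exceptional groups and conjectured their existence in general.

\smallskip
\noindent\textbf{Theorem D (Theorem \ref{thm:center}).} \textit{Let $\HH$ be the generic Hecke algebra of a complex reflection group $W$. The center of $\HH$ is free of rank $|\Irr(W)|$ and commutes with every base change. The cocenter $\HH/[\HH,\HH]$ has a basis consisting of braids that lift representatives of the conjugacy classes of $W$.}

\smallskip
Sections \ref{sec:hodge} and \ref{sec:mixed} are preparatory. They follow the pattern of Kempf--Ness metrics \cite{KN}, of Simpson's K\"ahler identities and circle action \cite{S}, and of the deformation theory of Goldman and Millson \cite{GM}. Section \ref{sec:center} proves Theorem D from the growth of solutions of a Knizhnik--Zamolodchikov system. The use of flags of eigenspaces there is inspired by He and Nie \cite{HN}. The remaining three sections prove Theorems C, A and B. The principle that Hodge degrees govern signatures is due to Schmid and Vilonen (see \cite{DV}). The degree conditions behind \eqref{eq:rec} resemble those for stable bases of Hilbert schemes, which Gorsky and Negu\c t \cite{GN} connected with canonical bases. The classification of reflection groups enters only through the freeness of Hecke algebras.

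\section{Preliminaries}

Fix a $W$-invariant Hermitian product on $\h$, linear in the first variable. Let $y_1,\dots,y_n$ be an orthonormal basis, and let $x_1,\dots,x_n$ be the dual basis of $\h^*$. For a reflection $s$, let $\pi_s$ be the orthogonal projection of $\h^*$ onto the line $(1-s)\h^*$, and let $\omega_s=\det_{\h^*}(s)$. Let $c$ be a conjugation invariant function on the reflections.

\begin{definition}
The algebra $\bH$ is the quotient of $T(\h\oplus\h^*)\rtimes W$ by the relations
$$[x_i,x_j]=[y_i,y_j]=0,\qquad [y_i,x_j]=\kappa_{ij}:=\delta_{ij}-\sum_sc(s)\langle y_i,\pi_sx_j\rangle\,s .$$
Category $\OO$ consists of the finitely generated $\bH$-modules on which $\h$ acts locally nilpotently.
\end{definition}

The Euler element is
\begin{equation}\label{eq:euler}
\eu=\sum_ix_iy_i+z,\qquad z=-\sum_s\frac{c(s)}{1-\omega_s}\,s,
\end{equation}
and $c_\sigma$ is the scalar by which $z$ acts on $\sigma$. We have $[\eu,x_i]=x_i$ and $[\eu,y_i]=-y_i$.

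We use the following facts from \cite[\S2]{GGOR}. Every $M\in\OO$ has finite length and is the sum of the finite-dimensional generalized eigenspaces $M[m]$ of $\eu$, called weight spaces. There are enough projectives, and they are free over $S(\h^*)$. The functor $M\mapsto\Hom_W(M/\h^*M,\sigma)$ is represented by a costandard module, whose endomorphisms are scalars. On $L=L(\lambda)$ the element $\eu$ is semisimple, and we write $L_k=L[c_\lambda+k]$. Among graded modules, $L$ is characterized by two properties: it is generated over $S(\h^*)$ by $L_0=\lambda$, and no nonzero vector of positive degree is killed by $\h$.

Put $c^\dagger(s)=\overline{c(s^{-1})}$. We also write $\dagger$ for adjoints. On a unitary $W$-module, $\kappa_{ji}^\dagger$ and $z^\dagger$ are the elements $\kappa_{ij}$ and $z$ for the parameter $c^\dagger$.

On $\wedge^\bullet\h^*$, let $e_i$ be multiplication by $x_i$ and let $\iota_i=e_i^\dagger$ be contraction with $y_i$. The half-Dirac operators on $M\otimes\wedge^\bullet\h^*$ are
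$$\partial=\sum_ix_i\otimes\iota_i,\qquad d=\sum_iy_i\otimes e_i .$$
Both have square zero, and the homology of $\partial$ is $H_\bullet(\h^*,M)$. Both preserve the finite-dimensional spaces
$$C^{m,\sigma}(M)=\bigoplus_pC_p,\qquad C_p=\text{the $\sigma$-isotypic part of }M[m-p]\otimes\wedge^p\h^* .$$
Let $E$ be the operator that acts on $C^{m,\sigma}(M)$ by the scalar $m-c_\sigma$.

A reflection $s$ acts on $\wedge^\bullet\h^*$ by $1-(1-\omega_s)\sum_{i,j}\langle y_j,\pi_sx_i\rangle e_j\iota_i$. It follows that
\begin{equation}\label{eq:E}
E=(m-z)\otimes1+\sum_{i,j}\kappa_{ji}\otimes e_j\iota_i\quad\text{on }M[m]\otimes\wedge^\bullet\h^* .
\end{equation}
We write $\{\ ,\ \}$ for anticommutators. Since $\{\partial,d\}=\sum x_iy_i\otimes1+\sum\kappa_{ji}\otimes e_j\iota_i$, we obtain the formula for the square of the Dirac operator \cite{C}:
\begin{equation}\label{eq:square}
\{\partial,d\}=E+\nu,
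\end{equation}
where $\nu\in\End_{\bH}(M)$ is the nilpotent part of $\eu$. In particular, $H_\bullet(\h^*,M)$ comes from the spaces $C^{c_\sigma,\sigma}(M)$.

\begin{definition}
A \emph{companion} on $M$ consists of commuting operators $x_i'$ that raise weights by $1$, and commuting operators $y_i'$ that lower weights by $1$, transforming under $W$ as the $x_i$ and $y_i$ do. Define $\partial'$ and $d'$ from them as above. For $e=0$ or $e=E$, put
$$Z=\{\partial,\partial'\},\quad Z'=\{d,d'\},\quad T=\{\partial,d'\}+\{\partial',d\}-e,\quad\square=\{\partial,d'\}-\{\partial',d\}.$$
\end{definition}

Expanding these operators and using \eqref{eq:E} gives
\begin{equation}\label{eq:coeff}
\begin{gathered}
Z=\sum_{i<j}([x_i,x'_j]+[x'_i,x_j])\otimes\iota_i\iota_j,\qquad
Z'=\sum_{i<j}([y_i,y'_j]+[y'_i,y_j])\otimes e_ie_j,\\
T=T_0\otimes1+\sum_{i,j}T_{ji}\otimes e_j\iota_i .
\end{gathered}
\end{equation}
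Here $T_0$ is an operator on $M$. We have $T_{ji}=[y_j,x_i']+[y_j',x_i]$ if $e=0$, and $T_{ji}=[y_j,x_i']+[y_j',x_i]-\kappa_{ji}$ if $e=E$. The next lemma is the inductive step for proving that $Z$, $Z'$ and $T$ vanish.

\begin{lemma}\label{lem:step}
Suppose that $Z,Z',T$ vanish on $C^{m-k,\tau}(M)$ for all integers $k\ge1$ and all $\tau$. Suppose that on $C=C^{m,\sigma}(M)$ the operators $\{\partial,d\}$ and $\{\partial',d'\}$ commute with $\partial,d,\partial',d'$, and that $T=0$ on $C_0$. Then the following hold on $C$.

\noindent(a) $Z$, $T$ and $Z'$ vanish on $C_p$ for $p\ne2$, $p\ne1$ and $p\ne0$ respectively.

\noindent(b) $[\square,\partial]=[Z,d]$, \ $[\square,\partial']=[d',Z]$, \ $[\square,d]=[\partial,Z']$ \ and \ $[\square,d']=[Z',\partial']$.

\noindent(c) $\square Z=-Z\square$ and $\square Z'=-Z'\square$.

\noindent(d) If $Z=Z'=0$, then $T\partial=T\partial'=Td=Td'=0$.
\end{lemma}

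\begin{proof}
(a) By \eqref{eq:coeff}, $Z$ vanishes on $M[m']\otimes\wedge^\bullet\h^*$ as soon as it vanishes in exterior degree $2$. The same holds for $Z'$ with degree $0$, and for $T$ with degrees $0$ and $1$. Take $m'=m-p$ and use the hypotheses.

(b) The four differentials have square zero. So the Jacobi identity gives
\begin{equation}\label{eq:jacobi}
[T,\partial]=[d,Z],\quad[T,\partial']=[d',Z],\quad[T,d]=[\partial,Z'],\quad[T,d']=[\partial',Z'].
\end{equation}
For the same reason $\square+T$ commutes with $\partial$ and $d'$, while $\square-T$ commutes with $\partial'$ and $d$. This proves (b).

(c) By (a) and \eqref{eq:jacobi}, we have $dZ=T\partial$ and $d'Z=T\partial'$ on $C_2$. Likewise $Zd=\partial T$ and $Zd'=\partial'T$ on $C_1$. Since $Z$ commutes with $\partial$ and $\partial'$, we also have $Z\partial=Z\partial'=0$ on $C_3$. Hence on $C_2$,
$$\square Z=\partial d'Z-\partial'dZ=\partial T\partial'-\partial'T\partial=Z(d\partial'-d'\partial)=-Z\square .$$
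The same computation on the dual space of $C$ gives the assertion for $Z'$.

(d) By \eqref{eq:jacobi}, $T$ commutes with the four differentials. They change the degree, and $T$ is concentrated in one degree.
\end{proof}

\section{Hodge decomposition for irreducible modules}\label{sec:hodge}

In this section $L=L(\lambda)$ need not be unitary. We prove the following decomposition.

\begin{theorem}\label{thm:hodge}
Let $c$ be real. There are a $W$-invariant inner product on $L$, an orthogonal $W$-stable decomposition $L=\bigoplus_{a,b\ge0}L^{a,b}$ with $L^{a,b}\subset L_{a+b}$, and operators $A_i$, $B_i$ of bidegrees $(1,0)$, $(0,1)$ such that
$$x_i=A_i+B_i,\qquad y_i=A_i^\dagger-B_i^\dagger .$$
Put $\partial_A=\sum A_i\otimes\iota_i$ and $\partial_B=\sum B_i\otimes\iota_i$. Let $\Delta=\{\partial,\partial^\dagger\}$, $\Delta_A=\{\partial_A,\partial_A^\dagger\}$ and $\Delta_B=\{\partial_B,\partial_B^\dagger\}$. Then
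\begin{equation}\label{eq:AB}
\partial_A^2=\partial_B^2=\{\partial_A,\partial_B\}=\{\partial_A,\partial_B^\dagger\}=0,\qquad
\Delta_A=\tfrac12(\Delta+E),\quad\Delta_B=\tfrac12(\Delta-E).
\end{equation}
\end{theorem}

In the next two lemmas $c$ is arbitrary. Fix a $W$-invariant inner product on $L_0$.

\begin{lemma}\label{lem:metric}
This product extends uniquely to a $W$-invariant inner product on $L$ such that the $L_k$ are orthogonal and $\sum_ix_ix_i^\dagger=\sum_iy_i^\dagger y_i$.
\end{lemma}

\begin{proof}
Suppose the product is given on $L_{k-1}$, where $k\geq1$. Choose an auxiliary invariant product on $L_k$, and let $S_1$ and $S_2$ be the two sums on $L_k$ computed with it. Both are positive definite, because $L$ is irreducible. Any other product has the form $(G\,\cdot,\cdot)$ with $G$ positive, and the condition becomes $GS_1G=S_2$. This says that $S_1^{1/2}GS_1^{1/2}$ is the positive square root of $S_1^{1/2}S_2S_1^{1/2}$. So $G$ exists, is unique, and commutes with $W$.
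\end{proof}

\begin{lemma}\label{lem:kahler}
For this product, $\{\partial,d^\dagger\}=0$ and $\{\partial,\partial^\dagger\}=\{d,d^\dagger\}$.
\end{lemma}

\begin{proof}
Take the companion $x_i'=-y_i^\dagger$, $y_i'=x_i^\dagger$, with $e=0$. Then $\{\partial',d'\}=-\bar E$ and
$$Z=-\{\partial,d^\dagger\},\quad Z'=-Z^\dagger,\quad T=\{\partial,\partial^\dagger\}-\{d,d^\dagger\},\quad\square=\{\partial,\partial^\dagger\}+\{d,d^\dagger\}.$$
We prove that $Z=T=0$ on $C^{c_\lambda+k,\sigma}(L)$ by induction on $k$. The case $k=0$ is trivial. For $k>0$, Lemma \ref{lem:metric} gives $T=0$ on $C_0$, so Lemma \ref{lem:step} applies. The operator $\square$ is positive definite on $C_0$ and positive semidefinite on $C_2$. Thus $\square Z=-Z\square$ forces $Z=0$. Part (d) of that lemma now gives $T^2=0$. Since $T$ is self-adjoint, $T=0$.
\end{proof}

For $r,t\in\C$, put $\tilde x_i=rx_i+ty_i^\dagger$ and $\tilde y_i=ry_i-tx_i^\dagger$. Lemma \ref{lem:kahler} and \eqref{eq:coeff} give
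\begin{equation}\label{eq:twistor}
[\tilde x_i,\tilde x_j]=[\tilde y_i,\tilde y_j]=0,\qquad[\tilde y_i,\tilde x_j]=r^2\kappa_{ij}-t^2\kappa_{ji}^\dagger .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Put $A_i=\frac12(x_i+y_i^\dagger)$ and $B_i=\frac12(x_i-y_i^\dagger)$. Since $E$ is real, \eqref{eq:AB} follows from \eqref{eq:square} and Lemma \ref{lem:kahler}.

Let $|u|=1$, and take $r=(1+u)/2$ and $t=(1-u)/2$ in \eqref{eq:twistor}. We find that the operators
$$x_i^u=A_i+uB_i,\qquad y_i^u=A_i^\dagger-\bar uB_i^\dagger$$
define another $\bH$-module structure $L^u$ on $L$. The operator $\sum x_iy_i=\eu-z$ is self-adjoint, so Lemma \ref{lem:metric} gives $\sum A_iB_i^\dagger=0$. Therefore
$$\sum x_i^u(x_i^u)^\dagger=\sum(y_i^u)^\dagger y_i^u=\sum x_ix_i^\dagger .$$
This operator is positive definite on $L_k$ for $k>0$. Hence there is an isomorphism $\rho(u):L\to L^u$ that is the identity on $L_0$. It is unitary, by the uniqueness in Lemma \ref{lem:metric}. So conjugation by $\rho(u)$ sends $x_i$ to $A_i+uB_i$ and $y_i^\dagger$ to $A_i-uB_i$. That is, it fixes $A_i$ and multiplies $B_i$ by $u$.

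Let $L^{a,b}$ be spanned by the images of $L_0$ under words with $a$ letters $A_i$ and $b$ letters $B_i$. These spaces span $L$, and $\rho(u)$ acts on $L^{a,b}$ by $u^b$. Hence they are orthogonal.
\end{proof}

We identify $H_\bullet(\h^*,L)$ with $\ker\Delta$. The operator $\Delta=\Delta_A+\Delta_B$ preserves each $L^{a,b}\otimes\wedge^p\h^*$. Its kernel there is the part of $H_p(\h^*,L)$ of \emph{Hodge type} $(a,b)$.

\section{Extension to the deformed category $\OO$}\label{sec:mixed}

In this section $c$ is real, and we extend the operators $A_i$, $B_i$ to reducible modules. Let $R=\C[[\varepsilon]]$, and let $\bH_R$ be the Cherednik algebra over $R$ with parameter $(1+\varepsilon)c$. Let $\widetilde\OO\supset\OO$ be the category of finite length $\bH_R$-modules with composition factors among the $L(\lambda)$.

Weight spaces and the spaces $C^{m,\sigma}$ are defined as before, and they are exact functors on $\widetilde\OO$. The symbols $\kappa_{ij}$, $c_\sigma$ and $E$ still refer to the undeformed parameter. Formula \eqref{eq:square} becomes $\{\partial,d\}=E+\nu-\varepsilon c_\sigma$ on $C^{m,\sigma}(M)$, where $\nu$ and $\varepsilon$ are endomorphisms of $M$. Formulas \eqref{eq:coeff} and Lemma \ref{lem:step} are unchanged. We take $e=E$ throughout.

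\begin{theorem}\label{thm:mixed}
Every $M\in\widetilde\OO$ has two companions $(x',y')$ and $(x'',y'')$, natural in $M$, with the following properties.

\noindent(a) On $L(\lambda)$ they are $(B,A^\dagger)$ and $(A,-B^\dagger)$.

\noindent(b) For each of them, $Z=Z'=T=0$.

\noindent(c) On $C^{c_\sigma,\sigma}(M)$ there are natural $W$-equivariant operators $\Xi'$, $\Xi''$ of degree $0$ such that $[\partial,\Xi']=\partial'$ and $[\partial,\Xi'']=\partial''$. They vanish on $\ker\Delta$ when $M$ is irreducible.
\end{theorem}

A natural transformation between exact functors is block triangular along a composition series. So it is invertible if it is invertible on irreducible modules. Its rank on $M$ is at least the sum of its ranks on the composition factors. The eigenvalues of a natural endomorphism are those on the composition factors.

\begin{lemma}\label{lem:gauge}
There are exact functors $V_\lambda$ from $\widetilde\OO$ to vector spaces, with $V_\lambda(L(\lambda))=\C$ and $V_\lambda(L(\mu))=0$ for $\mu\ne\lambda$, and a natural weight preserving isomorphism of $W$-modules
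$$g:\bigoplus_\lambda L(\lambda)\otimes V_\lambda(M)\longrightarrow M,$$
equal to the identity on each $L(\lambda)$, such that the companion $x_i'=gB_ig^{-1}$, $y_i'=gA_i^\dagger g^{-1}$ has the following properties. On every $C^{m,\sigma}(M)$ we have $T|_{C_0}=0$. If $m=c_\sigma$, then $C_0$ is the direct sum of a subspace killed by $d'$ and $\square$, and a $\square$-stable subspace containing $\partial'C_1$ on which $\square$ is invertible.
\end{lemma}

\begin{proof}
The weights lie in the well-ordered set $\bigcup_\lambda(c_\lambda+\Z_{\ge0})$. Suppose that $V_\lambda$ is defined for $c_\lambda<m$ and that $g$ is defined in weights less than $m$. Fix $\sigma$ and put $C=C^{m,\sigma}(M)$. Let $J$ be the $\sigma$-isotypic part of $\bigoplus_{c_\lambda<m}L(\lambda)[m]\otimes V_\lambda(M)$. Using $g$ in weight $m-1$, we have natural maps $\partial_A^\dagger:J\to C_1$ and $\partial_B:C_1\to J$. Put
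$$X=\partial\,\partial_A^\dagger:J\to C_0,\qquad Y=-\partial_B\,d:C_0\to J .$$
We look for $g:J\to C_0$ with
\begin{equation}\label{eq:riccati}
X-gYg=Eg,
\end{equation}
since this equation says that $T$ vanishes on $gJ$.

For $M=L(\lambda)$ with $c_\lambda<m$, we have $J=C_0$, $X=\Delta_A$ and $Y=\Delta_B$. Then $E^2/4+YX=\Delta^2/4$ is positive definite. For $M=L(\lambda)$ with $c_\lambda\ge m$, we have $J=0$, and also $C_0=0$ unless $\lambda=\sigma$ and $E=0$. So for every $M$ we can define a natural automorphism of $J$ by
$$S=|E|/2+(E^2/4+YX)^{1/2},$$
taking the square root with positive eigenvalues. It satisfies $S^2-|E|S=YX$. On irreducible modules it equals $\Delta_A$ if $E\ge0$, and $\Delta_B$ if $E<0$.

If $E>0$ then $X$ is invertible, and if $E<0$ then $Y$ is invertible. Put $g=XS^{-1}$ if $E\ge0$, and $g=Y^{-1}S$ if $E<0$. This solves \eqref{eq:riccati}, and it is the identity on irreducible modules. It is an isomorphism onto $C_0$ if $E\ne0$.

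If $E=0$, then $YX$ is invertible, so $C_0=gJ\oplus\ker Y$. Define $V_\sigma(M)=\Hom_W(\sigma,\ker Y)$, and extend $g$ by the identification $\sigma\otimes V_\sigma(M)=\ker Y$. The functor $V_\sigma$ is a direct summand of an exact functor, and it has the stated values on irreducible modules. On $\ker Y$ both $d'$ and $\partial'd=-gY$ vanish, hence so do $T$ and $\square$. Finally $\partial'C_1\subset gJ$, and on $J$ we have $\square g=X+gYg=2gS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Take the companion of Lemma \ref{lem:gauge}. It satisfies $\{\partial',d'\}=0$ by \eqref{eq:AB}, and it commutes with $\nu$ and $\varepsilon$ by naturality. We prove (b) on $C=C^{m,\sigma}(M)$ by induction on $m$, using Lemma \ref{lem:step}.

On irreducible modules $\square=\Delta$, and $\Delta\ge|E|$ by \eqref{eq:AB}. So the eigenvalues of $\square$ on $C$ are real and at least $|E|$. If $E\ne0$, Lemma \ref{lem:step}(c) gives $Z=Z'=0$. Then Lemma \ref{lem:step}(d) gives $T\square=0$, so $T=0$.

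Let $E=0$. Write $C=C^0\oplus C^+$, where $\square$ is nilpotent on $C^0$ and invertible on $C^+$. Both summands are exact functors of $M$. By Lemma \ref{lem:step}(c), $Z$ and $Z'$ kill $C^+$ and have image in $C^0$. By Lemma \ref{lem:gauge}, $d'C_0^0=0$ and $\partial'C_1\subset C_0^+$. Hence $d'Z=0$ and $Z'\partial'=0$. Lemma \ref{lem:step}(a),(b) now show that $\square$ commutes with $\partial'$ on $C_p$ for $p\ge2$, and with $d'$ on $C_p$ for $p\ge1$.

We claim that these maps vanish on $C^0_p$. By the construction of the companion, the rank of $\partial'$ on $C_p(M)$ is the sum of its ranks on the composition factors of $M$. On an irreducible module, $\partial'=\partial_B$ kills $C^0=\ker\Delta$. So this sum is at most the rank of $\partial'$ on $C_p^+(M)$. For $p\ge2$ the map $\partial'$ respects the decomposition of $C$, and therefore $\partial'C_p^0=0$. In the same way $d'C_p^0=0$ for $p\ge1$.

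For $v\in C_2^0$ we get $Zv=\partial'\partial v\in C^+$, so $Zv=0$. For $v\in C_0^0$ we get $Z'v=d'dv\in C^+$, so $Z'v=0$. Thus $Z=Z'=0$, and $\square$ commutes with all four differentials. In particular $\partial'C_1^0\subset C_0^0\cap C_0^+=0$. So $\partial'$ and $d'$ vanish on all of $C^0$, and hence so does $T$. On $C^+$ we have $T=0$ because $T\square=0$. This proves (b).

On $C^+$ we have $\{\partial,d'\}=\square/2$. Put $\Xi'=2\square^{-1}d'\partial'$ on $C^+$ and $\Xi'=0$ on $C^0$. Since $\partial'$ anticommutes with $\partial$, we get $[\partial,\Xi']=\partial'$. This proves (c) for the first companion.

The identities used in this proof and in Lemma \ref{lem:gauge} are preserved when we exchange $A$ and $B$ and change the signs of $y$, $\kappa$ and $E$. This produces a companion $(x'',-y'')$ equal to $(A,B^\dagger)$ on irreducible modules, and $(x'',y'')$ has the stated properties.
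\end{proof}

\section{The center of the Hecke algebra}\label{sec:center}

This section is independent of the previous two. Let $\hreg$ be the complement of the reflection hyperplanes, and let $p\in\hreg$. For a reflection hyperplane $H$, let $e_H$ be the order of its pointwise stabilizer. Let $\bA=\Z[q_{H,j}^{\pm1}]$, where $H$ is taken up to $W$-conjugacy and $0<j<e_H$. The generic Hecke algebra $\HH=\HH_p$ is the quotient of $\bA[\pi_1(\hreg/W,p)]$ by the relations $(\mathsf T-1)\prod_j(\mathsf T-q_{H,j})=0$, where $\mathsf T$ is a generator of the monodromy around $H$ \cite{BMR}. Rescaling the generators shows that there is no loss in taking one eigenvalue to be $1$. We use two known results.

\begin{itemize}
\item[(H1)] $\HH$ is a free $\bA$-module of rank $|W|$. See \cite{E} for a survey and \cite{T} for the last cases.
\item[(H2)] Each parameter $c$ determines a homomorphism $\bA\to\C$, and all homomorphisms arise in this way. The monodromy of a module in $\OO$ over $\hreg/W$ factors through the specialized algebra $\HH_c$. This functor $\mathrm{KZ}$ identifies finite-dimensional $\HH_c$-modules with the quotient of $\OO$ by the modules of proper support. The center of $\HH_c$ is isomorphic to $\End(\mathrm{Id}_\OO)$. See \cite[Theorems 5.13, 5.14, Corollary 5.18]{GGOR}.
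\end{itemize}

\begin{theorem}\label{thm:center}
The center of $\HH$ is a free $\bA$-module of rank $|\Irr(W)|$, and it commutes with every base change. The cocenter $\HH/[\HH,\HH]$ has a basis consisting of braids that lift representatives of the conjugacy classes of $W$.
\end{theorem}

The algebras $\HH_p$ form a $W$-equivariant local system on $\hreg$. We shall filter $\HH_p$ and follow the filtration degree of a central element as $p$ moves.

Fix $0<\theta<\pi/|W|$, and put
$$\varphi_w(p)=-\re\big(e^{i\theta}(p,wp)\big).$$
The numbers $-\re(e^{i\theta}\bar\zeta)$ with $\zeta^{|W|}=1$ are distinct, and the smallest occurs at $\zeta=1$. So the $\varphi_w$ are distinct Hermitian forms, and $\varphi_1<\varphi_w$ on $\hreg$ for $w\ne1$. Moreover $\varphi_{gwg^{-1}}(gp)=\varphi_w(p)$ for $g\in W$. Call $p$ \emph{generic} if the numbers $\varphi_w(p)$ are distinct.

For fixed $p\in\hreg$, define real linear functions and cones in $\h$ by
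$$f_w(y)=-\re\big(e^{i\theta}(y,wp)\big),\qquad K_w=\{y:\ f_w(y)<f_{w'}(y)\text{ for all }w'\ne w\}.$$
The cone $K_1$ is open and convex, contains $p$, and lies in $\hreg$. Also $K_w=wK_1$.

For each $w$, choose $\eta_w\in K_w$ such that the ray $p+\mathbb R_{\ge0}\eta_w$ lies in $\hreg$. This is possible because the hyperplanes have real codimension $2$. Let $\mathsf T_w$ be the braid that follows this ray until it is inside $K_w$, and then goes to $wp$ inside $K_w$. It lifts $w$. We call $(\mathsf T_w)_{w\in W}$ a \emph{frame} at $p$. The same vectors $\eta_w$ can be used at all points near $p$. So a frame remains a frame under small parallel transport.

\begin{proposition}\label{prop:frame}
Every frame is an $\bA$-basis of $\HH_p$. If $p$ is generic, then for each real $\varrho$ the span of $\{\mathsf T_w:\varphi_w(p)\le\varrho\}$ does not depend on the frame.
\end{proposition}

\begin{proof}
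After a small parallel transport we may assume that $p$ is generic. Fix any parameter $c$.

For $\xi\in\h^*$, the module $\bH\otimes_{S(\h)}\C_\xi$ is free over $\C[\h]$ with basis $W$. By the formula for Dunkl operators, its restriction to $\hreg$ is a $W$-equivariant flat connection whose flat sections satisfy
$$\mathrm d\Phi=-\Big(\mathrm{diag}\big(\mathrm d(w\xi)\big)_{w\in W}+\sum_sN_s\frac{\mathrm d\alpha_s}{\alpha_s}\Big)\Phi .$$
Here $\alpha_s$ is an equation of the hyperplane of $s$, and the $N_s$ are constant matrices. A braid from $p$ to $wp$ acts on germs at $p$ by applying $w$ and then continuing backwards along the path. The monodromy matrices are entire functions of $\xi$. Their Taylor expansions at $0$ give the monodromy of the modules $\bH/\bH\h^k\in\OO$. So by (H2) the germs at $p$ form an $\HH_c$-module for every $\xi$. We take $\xi=e^{i\theta}(\,\cdot\,,p)$, so that $f_w=-\re(w\xi)$.

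We use Perron's theorem \cite[Chapter X, \S11]{Ha}. Consider a system $\Psi'(r)=(D+o(1))\Psi(r)$ with $D$ constant. For each nonzero solution, $r^{-1}\log|\Psi(r)|$ converges as $r\to\infty$ to the real part of an eigenvalue of $D$, and each such real part occurs.

For a nonzero germ $\Phi$ at $y\in\hreg$, continued along the ray through $y$, the limit
$$\gamma_\Phi(y)=\lim_{r\to\infty}r^{-1}\log|\Phi(ry)|$$
therefore exists and is one of the numbers $f_w(y)$. The functions $r^{-1}\log|\Phi(ry)|$ are plurisubharmonic in $y$. By the differential equation they are locally Lipschitz, uniformly for $r\ge1$. So $\gamma_\Phi$ is continuous and plurisubharmonic, and it is piecewise linear.

A continuous, piecewise affine, subharmonic function of one complex variable is locally convex. Indeed, its normal derivative jumps upwards across each edge. So it is convex on segments that miss the vertices, and then on all segments by continuity. Thus $\gamma_\Phi$ is convex along every segment in $\hreg$.

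Choose $\Phi$ with $\gamma_\Phi(p)=f_1(p)$. By continuity $\gamma_\Phi=f_1$ on $K_1$, so $\gamma_{w\Phi}=f_w$ on $K_w$. Now continue $\mathsf T_w\Phi$ along the ray $p+t\eta_w$, $t\ge0$. Its growth rate is a convex function of $t$ which equals $f_w(p+t\eta_w)$ for large $t$. Its slopes are among the numbers $f_{w'}(\eta_w)$, and $f_w(\eta_w)$ is the least of them. So the slope is constant, and
$$\gamma_{\mathsf T_w\Phi}(p)=f_w(p)=\varphi_w(p).$$
These rates are distinct. Hence the $\mathsf T_w$ are linearly independent in $\HH_c$, and they form a basis by (H1). The span of those with $\varphi_w(p)\le\varrho$ consists of $0$ and the elements $h$ with $\gamma_{h\Phi}(p)\le\varrho$. So it does not depend on the frame.

It remains to pass to $\bA$. The determinant of a frame with respect to a basis of $\HH$ vanishes under no homomorphism $\bA\to\C$. It is therefore a monomial times an integer. Under the specialization of $\HH$ to the group ring of $W$ over $\Z[e^{2\pi i/|W|}]$, the frame becomes the basis $W$. So the integer is $\pm1$, and the frame is a basis. The transition matrix between two frames is triangular under every homomorphism $\bA\to\C$, so it is triangular over $\bA$.
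\end{proof}

We also need a lemma of convex geometry. Let $\mathcal F$ be a finite set of Hermitian forms on a nonzero Hermitian space $\h$. Call a continuous function $\gamma:\h\to\mathbb R$ \emph{admissible} if $\gamma(p)\in\{\varphi(p):\varphi\in\mathcal F\}$ for all $p$, and $\gamma(p)+C|p|^2$ is convex for some constant $C$.

Let $\varphi\in\mathcal F$ have eigenspaces $V_1,\dots,V_k$, listed by decreasing eigenvalue. Say that $\varphi$ \emph{leads} $\gamma$ if, for each $(p_1,\dots,p_k)$ in a dense open subset of $V_1\times\dots\times V_k$, the functions $\gamma$ and $\varphi$ agree at $p_1+tp_2+\dots+t^{k-1}p_k$ for all small $t>0$.

\begin{lemma}\label{lem:convex}
There are finitely many admissible functions, and each is led by some $\varphi\in\mathcal F$.
\end{lemma}

\begin{proof}
The set where the forms take distinct values is dense and has finitely many connected components. An admissible $\gamma$ equals a single form on each component. This proves finiteness, and it shows that $\gamma$ is homogeneous of degree $2$. Call $\varphi$ \emph{active} at $p$ if $\gamma=\varphi$ on a component whose closure contains $p$.

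We use induction on $\dim\h$. After subtracting a multiple of $|p|^2$ from $\gamma$ and from all the forms, we may assume that $\gamma\le0$ and that its zero set $\mathcal Z$ is not $\{0\}$. Let $\varphi$ be active at $p\in\mathcal Z$. The gradient of $\varphi+C|\cdot|^2$ at $p$ is a limit of gradients of the convex function $\gamma+C|\cdot|^2$, so it is a subgradient of that function at $p$. That function is at most $C|\cdot|^2$, with equality at $p$. Hence the gradient of $\varphi$ vanishes at $p$, that is, $p\in\ker\varphi$.

Let $\mathcal V$ be the set of intersections of kernels of forms in $\mathcal F$, including $\h$ itself. For $V\in\mathcal V$, let $V^\circ$ be the complement in $V$ of the smaller members of $\mathcal V$. It is connected. Choose $V$ maximal such that $V^\circ$ meets $\mathcal Z$. Then $V\ne0$.

If $p\in V^\circ\cap\mathcal Z$, every form active at $p$ has $V$ in its kernel. So for small $v\in V$ and small $v'\in V^\perp$, the value $\gamma(p+v+v')$ lies in a finite set that depends only on $v'$. By continuity it is a function $\gamma'(v')$ of $v'$ alone. This function extends by homogeneity to an admissible function on $V^\perp$, for the restrictions of the forms whose kernel contains $V$. It follows that $V^\circ\cap\mathcal Z$ is open and closed in $V^\circ$, and that $\gamma'$ is locally independent of $p$. Hence $V^\circ\subset\mathcal Z$, and one function $\gamma'$ serves for all $p\in V^\circ$.

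If $V=\h$, then $\gamma=0$ is a member of $\mathcal F$ and leads itself. Otherwise, we claim that $\gamma'<0$ away from $0$. Suppose that $\gamma'(v')=0$ with $v'\ne0$. Then $p+tv'\in\mathcal Z$ for all small $t>0$. Two of these points lie in $V'^\circ$ for the same $V'\in\mathcal V$. So $V'$ contains $p$ and $v'$, and is strictly larger than $V$. This contradicts the choice of $V$.

By induction, $\gamma'$ is led by $\varphi|_{V^\perp}$ for some $\varphi$ with $V\subset\ker\varphi$. The largest eigenvalue of $\varphi|_{V^\perp}$ is a value of $\gamma'$ on the unit sphere, so it is negative. Thus $V$ is the first eigenspace of $\varphi$, and $\varphi$ leads $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
Take $\mathcal F=\{\varphi_w\}$, and let $\mathcal C$ be a set of representatives of the conjugacy classes of $W$. There are finitely many admissible functions. So for each $w\in\mathcal C$ we can choose a generic point $p_w$ such that $\gamma(p_w)=\varphi_w(p_w)$ for every $\gamma$ led by $\varphi_w$. Choose a frame at $p_w$, and let $\psi_w$ be the coefficient of $\mathsf T_w$ in that frame.

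Let $\bA\to\Bbbk$ be a homomorphism to a field, and let $h\ne0$ be central in $\Bbbk\otimes_\bA\HH$. The monodromy of the local system of algebras over $\hreg/W$ is by inner automorphisms. So $h$ extends to a $W$-invariant flat section over $\hreg$. Near any point, write $h=\sum h_w\mathsf T_w$ in a frame and put
$$\gamma_h(p)=\max\{\varphi_w(p):h_w\ne0\}.$$
By Proposition \ref{prop:frame}, this is independent of the frame at generic points, hence everywhere by continuity. The translate by $g\in W$ of a frame is a frame, with indices conjugated by $g$. So $\gamma_h$ is a $W$-invariant function on $\hreg$.

For large $C$ the function $\gamma_h+C|p|^2$ is locally convex, with local Lipschitz constants bounded on bounded sets. A generic segment in $\h$ misses the hyperplanes. So $\gamma_h$ extends to an admissible function on $\h$. By Lemma \ref{lem:convex} and $W$-invariance, it is led by $\varphi_w$ for some $w\in\mathcal C$. Then $\gamma_h(p_w)=\varphi_w(p_w)$, which gives $\psi_w(h)\ne0$. Thus $(\psi_w)_{w\in\mathcal C}$ embeds the center of $\Bbbk\otimes\HH$ in $\Bbbk^{\mathcal C}$.

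Over the fraction field of $\bA$, the center and cocenter have dimension $|\mathcal C|$, by Tits' deformation theorem. The rank of a linear map cannot increase under specialization. Hence $\mathrm{ad}:\HH\to\End_\bA(\HH)$ has rank $|W|-|\mathcal C|$ over every residue field. Since $\bA$ is reduced, its kernel is a direct summand and commutes with base change. The map $(\psi_w)$ from this kernel to $\bA^{\mathcal C}$ is an isomorphism over every residue field, so it is an isomorphism.

For a nonzero trace $\tau$ on $\Bbbk\otimes\HH$, apply the same argument to $\mathcal F=\{-\varphi_w\}$ and the function $\max\{-\varphi_w(p):\tau(\mathsf T_w)\ne0\}$. We obtain braids $\mathsf T_w$, $w\in\mathcal C$, independent of $\Bbbk$, such that no nonzero trace vanishes on all of them. So they span the cocenter over every residue field, and hence over $\bA$. They are linearly independent because the generic dimension is $|\mathcal C|$.
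\end{proof}

\section{A Casselman--Osborne theorem for the Hodge grading}

The weight of a homology class of $W$-type $\sigma$ is always $c_\sigma$, by \eqref{eq:square}. In this section we prove the corresponding statement for its Hodge type.

\begin{theorem}\label{thm:CO}
Let $c$ be real. There is a function $\ell:\Irr(W)\to\C$ such that, if $\sigma$ occurs in $H_p(\h^*,L(\lambda))$ with Hodge type $(a,b)$, then
$$2b+p=\ell(\sigma)-\ell(\lambda).$$
\end{theorem}

With the companions of Theorem \ref{thm:mixed}, put $\delta x_i=x_i'-x_i''$ and $\delta y_i=y_i'-y_i''$.

\begin{lemma}\label{lem:inner}
There is a natural operator $\Theta$ on the modules in $\OO$ which commutes with $W$, preserves weights, and satisfies $[\Theta,x_i]=\delta x_i$ and $[\Theta,y_i]=\delta y_i$.
\end{lemma}

\begin{proof}
Category $\OO$ for $\bH_R$ has a projective generator $\bP_R$ whose weight spaces are free of finite rank over $R$. Its reduction $\bP=\bP_R/\varepsilon\bP_R$ is a projective generator of $\OO$. The algebra $\Gamma_R=\End(\bP_R)$ is free of finite rank over $R$, and its reduction is $\Gamma=\End(\bP)$. See \cite[\S2.4]{GGOR} and \cite[\S5.1]{R}.

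No difference $(1+\varepsilon)(c_\sigma-c_\tau)$ is a nonzero integer. So by \cite[Corollary 2.20]{GGOR}, the algebra $\Gamma_R[\varepsilon^{-1}]$ is split semisimple with $|\Irr(W)|$ simple factors. Hence the center of $\Gamma_R$ is a saturated submodule of rank $|\Irr(W)|$. By (H2) and Theorem \ref{thm:center}, the center of $\Gamma$ has dimension $|\Irr(W)|$. So every central element of $\Gamma$ lifts to a central element of $\Gamma_R$.

It follows that every $R$-linear derivation of $\Gamma_R$ is inner. Indeed, it has the form $\mathrm{ad}(\varepsilon^{-k}f)$ with $f\in\Gamma_R$ and $k\ge0$. If $k>0$, then $f$ is central modulo $\varepsilon$, and subtracting a central lift from $f$ lowers $k$.

The operators $\delta x_i$, $\delta y_i$ act compatibly on the modules $\bP_R/\varepsilon^k\bP_R\in\widetilde\OO$. Passing to the limit in each weight, we get $R$-linear operators on $\bP_R$ that commute with $\Gamma_R$. By Theorem \ref{thm:mixed}(b) and \eqref{eq:coeff},
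$$[x_i,\delta x_j]+[\delta x_i,x_j]=[y_i,\delta y_j]+[\delta y_i,y_j]=[y_i,\delta x_j]+[\delta y_i,x_j]=0 .$$
So the matrices $\left(\begin{smallmatrix}x_i&\delta x_i\\0&x_i\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}y_i&\delta y_i\\0&y_i\end{smallmatrix}\right)$ make $\bP_R\oplus\bP_R$ a self-extension of $\bP_R$, with weight spaces $\bP_R[m]\oplus\bP_R[m]$. It splits because $\bP_R$ is projective. A splitting $v\mapsto(\Theta v,v)$ gives an operator $\Theta$ on $\bP_R$ with the stated commutation properties.

Now $f\mapsto[\Theta,f]$ is an $R$-linear derivation of $\Gamma_R$. After subtracting an element of $\Gamma_R$, we may assume that $\Theta$ commutes with $\Gamma_R$. Its reduction on $\bP$ then commutes with $\Gamma$. Through presentations by sums of copies of $\bP$, it acts naturally on every module in $\OO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CO}]
On $L(\lambda)$ we have $\delta x_i=B_i-A_i$ and $\delta y_i=A_i^\dagger+B_i^\dagger$. These are also the commutators of $x_i$ and $y_i$ with the grading operator $b-a$, taken in the same order. By Schur's lemma, $\Theta$ acts on $L(\lambda)^{a,b}$ by $b-a+m_\lambda$ for some scalar $m_\lambda$.

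Fix $\sigma$. On $C^{c_\sigma,\sigma}(M)$ we have $[\Theta,\partial]=\partial'-\partial''$. So $\Theta+\Xi'-\Xi''$ commutes with $\partial$, by Theorem \ref{thm:mixed}(c). It induces natural endomorphisms of the functors
$$M\mapsto\Hom_W(\sigma,H_p(\h^*,M)),$$
compatible with the connecting homomorphisms.

We now shift dimensions as in \cite{CO}. For $p=0$ the dual functor is represented by a costandard module. So the endomorphism is a scalar $n_\sigma$, independent of $M$. For $p>0$, write $M$ as the quotient of a projective module by a submodule $M'$. Projective modules are free over $S(\h^*)$, so $H_p(\h^*,M)$ embeds in $H_{p-1}(\h^*,M')$. By induction the endomorphism is $n_\sigma$ for every $p$.

Take $M=L(\lambda)$. The operators $\Xi'$ and $\Xi''$ kill $\ker\Delta$. So a class of $W$-type $\sigma$ and Hodge type $(a,b)$ satisfies $b-a+m_\lambda=n_\sigma$. The case $\lambda=\sigma$, $p=0$ gives $n_\sigma=m_\sigma$. Since $E=0$, we also have $a+b+p=c_\sigma-c_\lambda$. Adding the two equations proves the theorem with $\ell(\sigma)=m_\sigma+c_\sigma$.
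\end{proof}

\section{Lie algebra cohomology and characters}

In this section we derive the recursion \eqref{eq:rec}. We keep the notation of the introduction.

\begin{theorem}\label{thm:KL}
Let $c$ be real, and let $L=L(\lambda)$.

\noindent(a) $\sum_{a,b}[L^{a,b}]\,q^{a+b}u^b=F(q,u)/\Lambda(q)$.

\noindent(b) $P_{\lambda\lambda}=1$. For $\sigma\ne\lambda$ we have $P_{\sigma\lambda}=0$ unless $k_\sigma\in\Z_{>0}$. In that case $P_{\sigma\lambda}$ is the unique polynomial without constant term such that, for some integer $l$,
\begin{equation}\label{eq:KL}
Q_{k_\sigma,\sigma}(v^2)=v^l\big(P_{\sigma\lambda}(-v)-P_{\sigma\lambda}(-v^{-1})\big).
\end{equation}

\noindent(c) $[L(\lambda)]=\sum_\sigma P_{\sigma\lambda}(-1)\,[M(\sigma)]$ in the Grothendieck group of $\OO$.
\end{theorem}

\begin{proof}
Let $\mathrm{ch}$ be the left side of (a). Define $F=\mathrm{ch}\cdot\Lambda(q)$ and $G=\mathrm{ch}\cdot\Lambda(uq)$. We must show that this $F$ satisfies \eqref{eq:rec}. Clearly $F_0=\lambda$. Let $F_{k,\sigma}$ and $G_{k,\sigma}$ be the coefficients of $q^k\sigma$. Since $\Lambda(uq)/\Lambda(q)=\sum_j\Omega_jq^j$, the first equation in \eqref{eq:rec} gives
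$$Q_{k,\sigma}=G_{k,\sigma}-F_{k,\sigma}.$$

Consider $C=C^{c_\lambda+k,\sigma}(L)$, on which $E=k-k_\sigma$. The differential $\partial_A$ preserves $b$, and $F_{k,\sigma}\,\sigma$ is the Euler characteristic of $(C,\partial_A)$ weighted by $u^b$. The differential $\partial_B$ preserves $b+p$, and $G_{k,\sigma}\,\sigma$ is the Euler characteristic of $(C,\partial_B)$ weighted by $u^{b+p}$. We apply \eqref{eq:AB} in three cases.

If $k>k_\sigma$, then $\Delta_A\ge E>0$. So $\partial_A$ is exact and $F_{k,\sigma}=0$.

If $k<k_\sigma$, then $\Delta_B\ge-E>0$. So $G_{k,\sigma}=0$ and $F_{k,\sigma}=-Q_{k,\sigma}$.

If $k=k_\sigma>0$, then $\Delta_A=\Delta_B=\Delta/2$. Both homologies are then the $\sigma$-isotypic part of $H_\bullet(\h^*,L)$. If this part is zero, then $F_{k,\sigma}=Q_{k,\sigma}=0$. Otherwise Theorem \ref{thm:CO} gives an integer $l$ with $b=(l-p)/2$ on it. Hence
$$F_{k,\sigma}(v^2)=v^lP_{\sigma\lambda}(-v^{-1}),\qquad G_{k,\sigma}(v^2)=v^lP_{\sigma\lambda}(-v),$$
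which proves \eqref{eq:KL}. We have $P_{\sigma\lambda}(0)=0$, because $H_0(\h^*,L)=\lambda$. So no cancellation occurs in \eqref{eq:KL}, and $l$ is the sum of the lowest and highest degrees of $Q_{k,\sigma}$. This gives $F_{k,\sigma}=-Q_{k,\sigma}^-$ and the uniqueness in (b).

The remaining assertions of (b) hold because homology occurs only where $E=0$. Finally $F(q,1)=\sum_\sigma P_{\sigma\lambda}(-1)q^{k_\sigma}\sigma$, and $M(\sigma)$ has graded character $\sigma/\Lambda(q)$. This proves (c).
\end{proof}

We now remove the assumption that $c$ is real. Part (c) above is an Euler characteristic identity, so it holds for every $c$.

\begin{proposition}\label{prop:complex}
Write $c=c'+ic''$ with $c'$ and $c''$ real parameters. Let $\tau$ be a real number that is transcendental over the field $\mathbb F$ generated by the values of $c'$ and $c''$ and by the roots of unity. Then $c$ and $c'+\tau c''$ have the same polynomials $P_{\sigma\lambda}$.
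\end{proposition}

\begin{proof}
Give $L=L(\lambda)$ the inner product of Lemma \ref{lem:metric}, and let $|t|<1$. By \eqref{eq:twistor}, the operators $x_i+ty_i^\dagger$ and $(y_i-tx_i^\dagger)/(1-t^2)$ make $L$ a module for the parameter
$$\frac{c-t^2c^\dagger}{1-t^2}=c'+\tau(t)c'',\qquad\tau(t)=i\,\frac{1+t^2}{1-t^2}.$$
Its homology is computed by $\partial+td^\dagger$. Suppose that $v$ is killed by this operator and by its adjoint. Then
$$|\partial v|^2+|\partial^\dagger v|^2=|t|^2\big(|d^\dagger v|^2+|dv|^2\big),$$
and Lemma \ref{lem:kahler} forces $\Delta v=0$. The converse is clear from the same lemma. So the homology is $\ker\Delta$ for all $|t|<1$. In particular the new module is generated by $L_0$.

For nonzero $v\in L_k$ with $k>0$, we have $|dv|=|\partial^\dagger v|\ne0$. Hence $(d-t\partial^\dagger)v\ne0$. So the new module is the irreducible module with lowest weight $\lambda$, and it has the same polynomials as $L$.

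Choose $t$ such that $\tau(t)$ is transcendental over $\mathbb F$. Some automorphism of $\C$ over $\mathbb F$ sends $\tau(t)$ to $\tau$. All representations of $W$ are defined over $\mathbb F$, so twisting by this automorphism preserves the $P_{\sigma\lambda}$.
\end{proof}

\begin{corollary}\label{cor:hecke}
Let $c$ be arbitrary.

\noindent(a) The irreducible $\HH_c$-modules are indexed by the $\lambda$ for which $\sum_\sigma P_{\sigma\lambda}(-1)\dim\sigma$ is nonzero, and this number is their dimension. The multiplicity of the module indexed by $\lambda$ in $\mathrm{KZ}(M(\sigma))$ is the $(\lambda,\sigma)$ entry of the inverse of the matrix $\big(P_{\sigma\lambda}(-1)\big)$.

\noindent(b) With $\chi$ the genuine character of \cite{HW}, the Dirac cohomology of $L(\lambda)$ is the sum over $\sigma$ of $P_{\sigma\lambda}(1)$ copies of $\sigma\otimes\chi^{-1}$.
\end{corollary}

\begin{proof}
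Part (a) follows from (H2), since $\mathrm{KZ}$ is exact and $\dim\mathrm{KZ}(M(\sigma))=\dim\sigma$. By \eqref{eq:KL}, each $P_{\sigma\lambda}$ is even or odd. So no $W$-type occurs in both even and odd homology. Under this parity condition, \cite[Theorem 6.3]{HW} and Poincar\'e duality identify the Dirac cohomology with $H_\bullet(\h^*,L(\lambda))\otimes\chi^{-1}$.
\end{proof}

\begin{example}
The group $G_4$ has linear characters $1,\omega,\omega^2$, a character $\mathbf 3$ of degree three, and characters $\mathbf 2_j=\mathbf 2_0\,\omega^j$ of degree two. Here $\mathbf 2_0$ is self-dual and $\h^*=\mathbf 2_1$. Take $\lambda=1$, and take $c$ with $k_\omega=k_{\omega^2}=6$. Then $k_{\mathbf 2_1}=k_{\mathbf 2_2}=3$, $k_{\mathbf 3}=4$ and $k_{\mathbf 2_0}=6$. The recursion gives $Q_{3,\mathbf 2_1}=Q_{3,\mathbf 2_2}=u^2-u^3$ and $Q_{4,\mathbf 3}=u^4-u^2$, and
$$F=1-(1-u)q\,\mathbf 2_1+(1-u)q^2(\omega^2-u\,\mathbf 3)+q^3\big((u-u^2)\mathbf 2_0-u^2\mathbf 2_1-u^2\mathbf 2_2\big)+u^2q^4\,\mathbf 3 .$$
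So $P_{\mathbf 2_1,1}=P_{\mathbf 2_2,1}=v$ and $P_{\mathbf 3,1}=v^2$. We get $F/\Lambda=1+uq\,\mathbf 2_1+u^2q^2\,\mathbf 3$, so $L(1)$ has dimension $6$.
\end{example}

\section{Signatures and unitary modules}

In this section $c$ is real. Then $L=L(\lambda)$ has a unique $W$-invariant Hermitian form which extends the inner product on $L_0$ and makes $x_i$ adjoint to $y_i$ \cite{ES}. The module is \emph{unitary} if this form is positive definite. Write $L_k=L_k^+\oplus L_k^-$ as an orthogonal sum of a positive and a negative definite $W$-submodule. The \emph{signature character} is $\sum_kq^k([L_k^+]-[L_k^-])$.

Define virtual characters $U_k$ of $W$ as follows. Put $U_0=\lambda$. For $k\ge1$, form
$$\sum_{p=1}^k(-1)^{p-1}[\wedge^p\h^*]\,U_{k-p}$$
and delete all constituents $\sigma$ with $k_\sigma=k$. The result is $U_k$. Let $N$ be the number of reflections in $W$.

\begin{theorem}\label{thm:unitary}
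The signature character of $L(\lambda)$ is $F(q,-1)/\Lambda(q)$. The following are equivalent.

\noindent(a) $L(\lambda)$ is unitary.

\noindent(b) For every $k$, each $W$-type $\sigma$ of $L_k$ satisfies $k_\sigma\le k$.

\noindent(c) For $1\le k\le N$, each constituent $\sigma$ of $U_k$ satisfies $k_\sigma\le k$.

\noindent In particular, unitarity depends only on the signs of the numbers $k_\sigma-k$ for $\sigma\in\Irr(W)$ and $1\le k\le N$.
\end{theorem}

The implication (a)$\Rightarrow$(b) is the Dirac inequality; compare \cite{ES,C}.

\begin{proof}
The operator $\rho(-1)$ acts on $L^{a,b}$ by $(-1)^b$, and it conjugates $x_i$ to $y_i^\dagger$. So the invariant form is $(\rho(-1)\,\cdot,\cdot)$. The formula for the signature character follows from Theorem \ref{thm:KL}(a).

Let $k\ge1$, and suppose that $L_j=L^{j,0}$ and $[L_j]=U_j$ for all $j<k$. Then $L_k=L^{k,0}\oplus L^{k-1,1}$. In exterior degree $0$, the operator $\partial_B^\dagger$ kills the first summand and $\partial_A^\dagger$ kills the second. By \eqref{eq:AB}, $E=\Delta>0$ on the first summand and $E=-\Delta<0$ on the second. So $L_k$ has no $W$-type with $k_\sigma=k$, and its negative part $L^{k-1,1}$ is the sum of the $W$-types with $k_\sigma>k$. For $k_\sigma\ne k$ the complex $C^{c_\lambda+k,\sigma}(L)$ is exact, by \eqref{eq:square}. Hence $[L_k]=U_k$.

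By induction, (a) and (b) are each equivalent to the condition in (c) for all $k\geq1$. Suppose that this condition first fails in degree $k$, for the $W$-type $\sigma$. Then $k$ is the lowest degree in which $\sigma$ occurs in $L$. The coinvariant algebra of $W$ has top degree $N$, so $L$ is generated over $S(\h^*)^W$ in degrees at most $N$. Therefore $k\le N$.
\end{proof}

\end{document}
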